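\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{conjecture}[dummy]{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Def}{Def}
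\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Moduli of finite flat commutative group schemes]{The moduli stack of finite flat commutative group schemes is syntomic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stack of finite locally free commutative group schemes of any given order is flat and a local complete intersection over $\Z$. The miniversal deformation ring of a group $G$ over a perfect field has $2ab$ generators and $ab$ relations, where $a$ and $b$ are the dimensions of the Lie algebras of $G$ and of its Cartier dual. It follows that the lifting theorem of Oort and Mumford holds over every ring, and that the schemes of finite subgroups of a universal $p$-divisible group are flat over $\Z_p$ in every dimension. We also determine exactly the complete local rings to which all finite commutative group schemes lift, and prove a parallel result for polarized abelian varieties. There is no restriction on the prime $p$.
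\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{OM} Oort and Mumford proved that a finite commutative group scheme over a field of characteristic $p$ can be lifted to characteristic zero. Let $\cM_N$ be the algebraic stack of finite locally free commutative group schemes of order $N$. Their theorem says that the generic fibre of $\cM_N\to\Spec\Z$ is dense. It leaves open whether $\cM_N$ is flat over $\Z$, that is, whether groups over non-reduced rings also come from characteristic zero. It also gives no information on the singularities of $\cM_N$.

These questions have been answered for particular classes of groups. Tate and Oort \cite{TO} described $\cM_p$ by a single equation. Grothendieck proved that truncated Barsotti--Tate groups are unobstructed when deformed as such \cite{Il}. The flatness theorem of G\"ortz \cite{Go} covers isogenies whose kernel is killed by $p$. Subgroups of arbitrary order were treated by Katz and Mazur \cite{KM} for elliptic curves, and by Strickland \cite{St} for one-dimensional formal groups. More recently, Madapusi--Mondal \cite{MM} and Kothari--Mundinger \cite{KoM} have given classifications over general $p$-adic bases. To our knowledge, however, the flatness and the local structure of $\cM_N$ have remained open.

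The purpose of this article is to settle both questions. The strategy is the one used by Mumford, Norman and Oort for polarized abelian varieties \cite{Oo,NO}: one bounds the number of equations, and then the dimension of the special fibre. For the first step we resolve a finite group by $p$-divisible groups, and show that the resolution can be carried along any deformation of the group. For the second we count Dieudonn\'e modules over finite fields. We do not need to classify them. Once semilinearity is forgotten they have a simple normal form, and this is enough for the count. The same normal form produces explicit lifts.

\subsection*{Our results}
By a \emph{finite flat group} we always mean a finite locally free commutative group scheme. We write $G^\vee$ for the Cartier dual of $G$. Throughout, $k$ is a perfect field of characteristic $p$ and $W=W(k)$. A finite flat group over $k$ is \emph{ordinary} if its local-local part is zero. A morphism is \emph{syntomic} if it is flat and locally of finite presentation, and its fibres are local complete intersections.

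\begin{mainthm}\label{A}
The stack $\cM_N$ is syntomic over $\Z$, of pure relative dimension zero. For every prime $p$, the ordinary locus is dense in $\cM_N\otimes\F_p$.

Let $G$ be a finite flat group over $k$, and set $a=\dim\Lie G$ and $b=\dim\Lie G^\vee$. The miniversal ring for deformations of $G$ as a commutative group scheme has the form
$$
R_G\cong W[[x_1,\dots,x_{2ab}]]/(f_1,\dots,f_{ab}),
$$
where $p,f_1,\dots,f_{ab}$ is a regular sequence and $R_G/p$ has embedding dimension $2ab$.
\end{mainthm}

For $G=\alpha_p$ we have $a=b=1$, and $R_G$ is the ring $W[[x,y]]/(xy-p)$ of Tate and Oort. Theorem \ref{A} and its proof have the following consequences.

\begin{mainthm}\label{B}
\leavevmode
\begin{enumerate}
\item Let $G$ be a finite flat group of order $N$ over an arbitrary ring $A$. Then $G$ is the base change of a finite flat group over a reduced syntomic $\Z$-algebra. In particular, $G$ lifts along a surjection $B\to A$ with $B$ reduced and torsion-free.
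\item Let $H$ be the universal deformation of a $p$-divisible group over $k$ of dimension $d$ and height $c+d$. The scheme $\Sub_n(H)$ of finite flat subgroups of $H$ of order $p^n$ is flat over $W$, and is a local complete intersection of dimension $cd+1$.
\end{enumerate}
\end{mainthm}

For $d=1$, the second statement is contained in \cite{KM,St}. In that case $\Sub_n(H)$ is finite over the deformation space, which is no longer true in general.

Our last result identifies the rings over which lifts always exist.

\begin{mainthm}\label{C}
Let $(A,\m)$ be a complete noetherian local ring with residue field $k$.
\begin{enumerate}
\item All finite flat groups over $k$ lift to $A$ if and only if $p=xy$ for some $x,y\in\m$. In that case all isogenies of $p$-divisible groups over $k$ lift to $A$ as well.
\item If $p=x_1y_1+x_2y_2$ with $x_i,y_i\in\m$, then all polarized abelian varieties over $k$ lift to $A$. For $k=\overline{\F}_p$ the converse holds.
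\end{enumerate}
\end{mainthm}

Thus a ring which carries a lift of $\alpha_p$ carries a lift of every finite flat group. Both conditions hold for every ramified discrete valuation ring, for example $W[\sqrt p\,]$. Lifting over bases of small ramification was studied by Badra \cite{Ba} for finite groups, and by Norman \cite{No} for polarized abelian varieties. Theorem \ref{C} needs no bound on the ramification and includes $p=2$. Its proof relies on Lau's classification by Breuil modules \cite{La}.

\subsection{Future work}
It is essential to our argument that a deformation of $G$ is not required to have the same exponent as $G$. Imposing an exponent introduces additional equations, and the dimension count no longer implies flatness. The same difficulty arises for the spaces of isogenies between principally polarized abelian varieties in \cite[Ch.~VII]{FC}. We do not treat these problems here, and state a conjecture at the end of the paper. Lee and Madapusi have announced a construction of integral Hecke correspondences for general reductive groups, based on the Vinberg monoid. It would be interesting to compare it with $\Sub_n(H)$.

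\section{Flatness}

\subsection{Deformations and Cartier duality}
We begin with the standard results that we shall use. A finite flat group is killed by its order, by a theorem of Deligne \cite[\S1]{TO}. Over a local ring it is a closed subgroup of an abelian scheme, by a theorem of Raynaud \cite[Th\'eor\`eme 3.1.1]{BBM}. Hence a finite flat group of $p$-power order over a local ring is a closed subgroup of a $p$-divisible group. The quotient is again $p$-divisible.

Deformation functors are defined on artinian local $W$-algebras with residue field $k$. A surjection $A'\to A$ of such algebras is \emph{small} if its kernel $I$ is killed by the maximal ideal of $A'$. For a $p$-divisible group $H$ over $A$ with special fibre $H_0$, put
$$
T_H=\Lie H_0,\qquad \Omega_H=(\Lie H_0^\vee)^*.
$$
These $k$-vector spaces are covariant in $H$. If $H$ has dimension $d$ and height $c+d$, they have dimensions $d$ and $c$. The functor $T$ preserves short exact sequences, because it is left exact and dimension is additive. By Cartier duality, so does $\Omega$.

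\begin{lemma}\label{GM}
Let $A'\to A$ be small with kernel $I$.
\begin{enumerate}
\item A $p$-divisible group $H$ over $A$ lifts to $A'$. The isomorphism classes of lifts form a torsor under $\Hom_k(\Omega_H,T_H)\otimes I$.
\item Let $u:H\to K$ be a homomorphism and let $H',K'$ be lifts. There is a class $o(u)\in\Hom_k(\Omega_H,T_K)\otimes I$ which vanishes if and only if $u$ lifts to $H'\to K'$. The lift is then unique.
\item Replacing $H',K'$ by $H'+h,K'+h'$ adds $T_uh-h'\Omega_u$ to $o(u)$. For composable homomorphisms, $o(u_2u_1)=T_{u_2}o(u_1)+o(u_2)\Omega_{u_1}$.
\end{enumerate}
These constructions are compatible with maps of small surjections.
\end{lemma}

\begin{proof}
Give $I$ the trivial divided powers, which are nilpotent. The covariant crystal of $H$ gives a free $A'$-module $D(H)$, whose reduction to $A$ is an extension of $\Lie H$ by $\omega_{H^\vee}$. By the Grothendieck--Messing theorem \cite[Ch.~V, Theorem 1.6]{Me}, the category of $p$-divisible groups over $A'$ is equivalent to that of pairs $(H,\mathrm{Fil})$, where $\mathrm{Fil}\subset D(H)$ is a direct summand lifting $\omega_{H^\vee}$. This gives (1). For (2), let $o(u)$ be the composite
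$$
\mathrm{Fil}_{H'}\longrightarrow D(H)\longrightarrow D(K)\longrightarrow D(K)/\mathrm{Fil}_{K'},
$$
which is zero modulo $I$. The formulas in (3) follow by writing $D(u)$ in block form.
\end{proof}

Fix an isogeny $\phi:H_0\to K_0$ of $p$-divisible groups over $k$, of dimension $d$ and height $c+d$. Deformations of the pair $(H_0,K_0)$ are pro-represented by $R_0=W[[t_1,\dots,t_{2cd}]]$; see \cite{Il}. Those to which $\phi$ lifts are pro-represented by a quotient $R_\phi=R_0/J$, and the lift is again an isogeny \cite[Proposition 2.9]{RZ}.

\begin{lemma}\label{equations}
The ideal $J$ is generated by $cd$ elements. If $G=\ker\phi$, $a=\dim\Lie G$ and $b=\dim\Lie G^\vee$, then $R_\phi/p$ has embedding dimension $cd+ab$.
\end{lemma}

\begin{proof}
Let $\m$ be the maximal ideal of $R_0$. The surjection
$$
A'=R_0/(\m J+\m^r)\longrightarrow A=R_0/(J+\m^r)
$$
is small. For large $r$ its kernel is $I=J/\m J$, by the Artin--Rees lemma. Consider the universal isogeny over $A$ and the universal pair of groups over $A'$. The obstruction has $cd$ coordinates in $I$; let $I_0$ be their span. The isogeny lifts to $A'/I_0$, so $J$ maps to zero in that ring. Thus $I=I_0$, and Nakayama's lemma gives the first claim.

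By Lemma \ref{GM}, the tangent space of $R_\phi/p$ is the kernel of the map
$$
\Hom(\Omega_{H_0},T_{H_0})\oplus\Hom(\Omega_{K_0},T_{K_0})\longrightarrow\Hom(\Omega_{H_0},T_{K_0})
$$
sending $(h,h')$ to $T_\phi h-h'\Omega_\phi$. The cokernel of this map is $\Hom(\ker\Omega_\phi,\coker T_\phi)$. The map $T_\phi$ goes between spaces of equal dimension and has kernel $\Lie G$, so $\dim\coker T_\phi=a$. Since $\ker\phi^\vee=G^\vee$, the same argument gives $\dim\ker\Omega_\phi=b$. The tangent space therefore has dimension $2cd-(cd-ab)$.
\end{proof}

The next proposition lets us pass from isogenies to their kernels.

\begin{proposition}\label{embedding}
Let $A'\to A$ be small with kernel $I$. Let $G'$ be a finite flat group of $p$-power order over $A'$, with reduction $G$. Let $i:G\to H$ be a closed embedding in a $p$-divisible group over $A$. Then there is a lift $H'$ of $H$ with a homomorphism $i':G'\to H'$ lifting $i$. The isomorphism classes of such pairs $(H',i')$ form a torsor under
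$$
\Hom_k(\Omega_{H/G},T_H)\otimes I.
$$
\end{proposition}

\begin{proof}
Any such $i'$ is a closed embedding, by Nakayama's lemma. Choose an auxiliary closed embedding of $G'$ in a $p$-divisible group $P'$. Let $\pi':P'\to Q'=P'/G'$ be the quotient map, and let $\pi:P\to Q$ be its reduction. The push-out $E=(H\times P)/G$ of $H\leftarrow G\to P$ is $p$-divisible. It lies in two exact sequences
\begin{equation}\label{two}
0\to P\xrightarrow{\,j\,}E\to H/G\to0,\qquad 0\to H\to E\xrightarrow{\,q\,}Q\to0,
\end{equation}
and $qj=\pi$.

We claim that the pairs $(H',i')$ correspond bijectively to the lifts $E'$ of $E$ for which $j$ and $q$ lift to maps $j':P'\to E'$ and $q':E'\to Q'$. In one direction we take the push-out. Conversely, suppose that $E'$ is given. Then $q'j'=\pi'$ by uniqueness of lifts. Each map $E'[p^r]\to Q'[p^r]$ is faithfully flat, because its reduction is. So $H'=\ker q'$ has finite flat $p^r$-torsion, and $p$ is surjective on $H'$ by the snake lemma. Thus $H'$ is a $p$-divisible group lifting $H$, and $i'=j'|_{G'}$ lifts $i$. The natural map from the push-out of $H'\leftarrow G'\to P'$ to $E'$ is a map of extensions of $Q'$ by $H'$, hence an isomorphism. The two constructions are therefore inverse to each other.

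Now choose any lift $E'$ of $E$. Since $\pi$ lifts, Lemma \ref{GM} gives
\begin{equation}\label{compatible}
T_q\,o(j)+o(q)\,\Omega_j=0.
\end{equation}
Both $j$ and $q$ lift to $E'+h$ exactly when
$$
h\,\Omega_j=o(j),\qquad T_q\,h=-o(q).
$$
By \eqref{two}, $\Omega_j$ is injective and $T_q$ is surjective. Choose a retraction $\rho$ of $\Omega_j$ and a section $s$ of $T_q$. By \eqref{compatible},
$$
h=o(j)\rho-s\,o(q)(1-\Omega_j\rho)
$$
solves both equations. The solutions form a torsor under $\Hom_k(\coker\Omega_j,\ker T_q)\otimes I$. Finally, \eqref{two} identifies $\coker\Omega_j$ with $\Omega_{H/G}$, and $\ker T_q$ with $T_H$.
\end{proof}

Let $X_N$ be the scheme whose $A$-points are the commutative and cocommutative Hopf algebra structures on $A^N$. It is affine of finite type over $\Z$, with the structure constants as coordinates. It classifies finite flat groups $G$ of order $N$ with a basis of $\cO(G)$, and
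$$
\cM_N=[X_N/\mathrm{GL}_N].
$$

\begin{corollary}\label{comparison}
Let $G=\ker\phi$ have order $N$, and choose a basis of $\cO(G)$. Let $S$ be the completed local ring of $X_N\otimes W$ at the resulting $k$-point. There are isomorphisms of $W$-algebras
$$
R_\phi[[u_1,\dots,u_{N^2}]]\cong S[[y_1,\dots,y_{cd}]],\qquad S\cong R_G[[z_1,\dots,z_{N^2-ab}]].
$$
\end{corollary}

\begin{proof}
The ring $R_\phi[[u_1,\dots,u_{N^2}]]$ pro-represents deformations of $\phi$ together with a lift of the chosen basis. Taking the kernel makes it an $S$-algebra. An isogeny is determined by the embedding of its kernel, so this algebra is formally smooth by Proposition \ref{embedding}.

To compute its relative tangent space $L$, apply that proposition to $k\oplus I\to k$, with $G'$ and $P'$ constant, and use the constant lift as a base point. We obtain bijections
$$
L\otimes I\cong\Hom_k(\Omega_{K_0},T_{H_0})\otimes I
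$$
which are natural in the finite-dimensional vector space $I$. By Yoneda's lemma, $\dim L=cd$. This gives the first isomorphism.

The functor $\Def_G$ of isomorphism classes of deformations of $G$ has a hull $R_G$, by Schlessinger's criterion \cite{Sc}. The map $\Spf S\to\Def_G$ is formally smooth, since bases lift. Hence $S$ is a power series ring over $R_G$, and the number of variables is the dimension of the kernel of the map on tangent spaces. This kernel is the quotient of $\mathfrak{gl}_N(k)$ by the space of automorphisms of $G\otimes k[\epsilon]$ lifting the identity.

Subtracting the identity identifies such automorphisms with homomorphisms from $G$ to the vector group $\Lie G\otimes\mathbb{G}_a$. By Cartier duality, $\Hom(G,\mathbb{G}_a)=\Lie G^\vee$: both are the space of primitive elements of $\cO(G)$. These automorphisms therefore form a space of dimension $ab$.
\end{proof}

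\subsection{Counting Dieudonn\'e modules}
We now bound the dimension of $X_{p^n}\otimes\F_p$. Write $\sigma$ for the Frobenius of $W$, and put $M^\sigma=W\otimes_{\sigma,W}M$ and $W_m=W/p^m$. Finite flat groups of order $p^n$ over $k$ are equivalent to Dieudonn\'e modules of length $n$. These are $W$-modules $M$ of length $n$ with linear maps $F:M^\sigma\to M$ and $V:M\to M^\sigma$ such that $FV=p$ and $VF=p$.

\begin{definition}
A \emph{cycle} is a tuple $\tau=(M_0,M_1,f,v)$, where $M_0$ and $M_1$ are $W$-modules of finite length, and $f:M_1\to M_0$ and $v:M_0\to M_1$ are linear maps with $fv=p$ and $vf=p$. It is \emph{balanced} if $M_0\cong M_1$ as $W$-modules.
\end{definition}

A Dieudonn\'e module gives a balanced cycle $(M,M^\sigma,F,V)$. Conversely, it is recovered from a cycle together with an isomorphism $\theta:M_0^\sigma\to M_1$, by setting $F=f\theta$ and $V=\theta^{-1}v$.

We shall use the following balanced cycles. The \emph{even blocks} of level $m\geq1$ are
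$$
(W_m,W_m,1,p)\quad\text{and}\quad(W_m,W_m,p,1).
$$
The \emph{odd block} of level $m\geq0$ is given by
$$
M_0=M_1=W_{m+1}\oplus W_m,\qquad f=v=\begin{pmatrix}0&p\\1&0\end{pmatrix}.
$$
Here $1:W_{m+1}\to W_m$ is the projection, and $p:W_m\to W_{m+1}$ is induced by multiplication by $p$.

\begin{lemma}\label{blocks}
Every balanced cycle $\tau$ is a direct sum of even and odd blocks. If the odd block of level $m$ occurs $r_m$ times, then
$$
\len_W\End(\tau)=\len_W\End_W(M_0)+\sum_m r_m^2.
$$
\end{lemma}

\begin{proof}
Cycles are the modules of finite length over the order
$\Lambda=\left(\begin{smallmatrix}W&W\\pW&W\end{smallmatrix}\right)$.
The rings $\Lambda/p^r$ are artinian serial rings. By Nakayama's theorem \cite{Na}, every cycle is a direct sum of quotients of the two indecomposable projective $\Lambda$-modules. Let $U_i(\ell)$ be the quotient of length $\ell$ generated by an element of $M_i$. It is uniserial, and its composition factors lie alternately in $M_0$ and $M_1$. For even $\ell$ these modules are the even blocks. For odd $\ell$ they are
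$$
U_0(2m+1)=(W_{m+1},W_m,p,1),\qquad U_1(2m+1)=(W_m,W_{m+1},1,p).
$$
The sum of these two is the odd block of level $m$.

Let $r_m$ and $s_m$ be their multiplicities in $\tau$. Comparing the multiplicity of $W_j$ in $M_0$ and $M_1$ gives $r_{j-1}+s_j=r_j+s_{j-1}$ for $j\geq1$. So $r_j-s_j$ is independent of $j$. It is zero for large $j$, which proves the first claim.

Put $\mu=\min(\ell,\ell')$. The length of $\Hom(U_i(\ell),U_{i'}(\ell'))$ is the number of composition factors lying in $M_i$ among the lowest $\mu$ factors of $U_{i'}(\ell')$. If $\mu$ is even, this number is $\mu/2$. If $\mu$ is odd, it is $(\mu\pm1)/2$, and changing either $i$ or $i'$ changes the sign. These signs cancel when we sum over an odd block. For blocks $B,B'$ of levels $m,m'$, we obtain the following lengths, for maps in either direction:
$$
\begin{array}{c|c|c}
B,\ B'&\Hom(B,B')&\Hom_W(B_0,B'_0)\\ \hline
\text{even, even}&\min(m,m')&\min(m,m')\\
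\text{even, odd}&\min(2m,2m'+1)&\min(m,m')+\min(m,m'+1)\\
\text{odd, odd}&4\min(m,m')+2&4\min(m,m')+2-\delta_{mm'}
\end{array}
$$
The two entries in the second row are equal. Summing over all ordered pairs of blocks gives the formula.
\end{proof}

\begin{proposition}\label{dimension}
Let $N=p^n$. The scheme $X_N\otimes\F_p$ has dimension at most $N^2$. Its non-ordinary locus is closed, of dimension at most $N^2-1$.
\end{proposition}

\begin{proof}
A group $G$ of order $p^n$ is ordinary exactly when $|G(\bar k)|\cdot|G^\vee(\bar k)|$ takes its largest possible value $p^n$. This product is lower semicontinuous in families, so the non-ordinary locus is closed.

Take $k=\F_q$, and let $q$ vary. All implied constants below depend only on $n$. The orbit-stabilizer formula gives
\begin{equation}\label{mass}
\frac{|X_N(\F_q)|}{|\mathrm{GL}_N(\F_q)|}=\sum_G\frac1{|\Aut G|}=\sum_\tau\frac{|\mathrm{Isom}_W(M_0^\sigma,M_1)|}{|\Aut\tau|}.
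\end{equation}
The sums run over the isomorphism classes of groups of order $p^n$, and of balanced cycles with $\len M_0=n$. By Lemma \ref{blocks}, the number of terms on the right is bounded independently of $q$.

A non-zero polynomial of degree $e$ on an $\F_q$-vector space vanishes on a proportion at most $e/q$ of its points. An endomorphism of $\tau$ is invertible if and only if its determinant on $(M_0\oplus M_1)/p$ is non-zero. Therefore
$$
|\Aut\tau|=q^{\len\End(\tau)}(1+O(q^{-1})),
$$
and the same estimate holds for the module $M_0$. By Lemma \ref{blocks}, the term of \eqref{mass} indexed by $\tau$ is
$$
q^{-\sum r_m^2}(1+O(q^{-1})).
$$
Thus the sum is $O(1)$, and the cycles containing an odd block contribute $O(q^{-1})$.

Suppose that $\tau$ has only even blocks. Write $M_0=M_1=M'\oplus M''$, with $f=1\oplus p$ and $v=p\oplus1$. Identify $M_0^\sigma$ with $M_0$ using the standard generators, so that $\theta\in\Aut_W(M_0)$. Let $\bar\theta$ be its reduction modulo $p$. Outside a proportion $O(q^{-1})$ of the choices of $\theta$, the diagonal block of $\bar\theta$ on $M'/p$ is invertible. The diagonal block of $\bar\theta^{-1}$ on $M''/p$ is then invertible too.

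For such $\theta$, all iterates of $F$ on $M_0/p$ have rank $\dim M'/p$, and all iterates of $V$ have rank $\dim M''/p$. These ranks add up to $\dim M_0/p$. Hence the summand on which both $F$ and $V$ are nilpotent is zero, and the group is ordinary.

We conclude that $X_N$ has $O(q^{N^2})$ points over $\F_q$, of which $O(q^{N^2-1})$ are non-ordinary. The Lang--Weil estimates \cite{LW} give the two bounds.
\end{proof}

\subsection{The moduli stack}

\begin{theorem}\label{isogeny}
Let $\phi$ be an isogeny of $p$-divisible groups over $k$, of dimension $d$ and height $c+d$. Then $R_\phi$ is a complete intersection, flat over $W$, and $\dim R_\phi/p=cd$.
\end{theorem}

\begin{proof}
Corollary \ref{comparison} and Proposition \ref{dimension} give
$$
\dim R_\phi/p=\dim S/p+cd-N^2\leq cd.
$$
By Lemma \ref{equations}, $R_\phi/p=R_0/(g_1,\dots,g_{cd},p)$ for some $g_i$ generating $J$. The ring $R_0$ is regular of dimension $2cd+1$. Hence equality holds, and $g_1,\dots,g_{cd},p$ is a regular sequence. In particular, $p$ is not a zero divisor in $R_\phi$.
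\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The primary decomposition of a finite flat group identifies $\cM_N$ with the product of the stacks $\cM_{p^n}$, where $p^n$ runs over the prime powers exactly dividing $N$. Over $\Z[1/p]$, the stack $\cM_{p^n}$ is the disjoint union of the stacks $B\Aut(\Gamma)$, for $\Gamma$ an abelian group of order $p^n$. It is therefore \'etale there. So for all the assertions we may assume that $N=p^n$ and work at points of characteristic $p$.

Let $G$ have order $N$ over $k$, and write it as the kernel of an isogeny $\phi$. By Corollary \ref{comparison} and Theorem \ref{isogeny}, the rings $S$ and $R_G$ are complete intersections, flat over $W$, with
$$
\dim S/p=N^2,\qquad\dim R_G/p=ab.
$$
Taking $k$ finite, we obtain as $S$ the completed local ring at any closed point of $X_N$ of characteristic $p$. The syntomic locus is open, so $X_N$ is syntomic over $\Z$ of pure relative dimension $N^2$. This proves the assertion about $\cM_N$. By Proposition \ref{dimension}, the non-ordinary locus contains no irreducible component of $X_N\otimes\F_p$, so its complement is dense.

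Finally, Lemma \ref{equations} and Corollary \ref{comparison} show that $R_G/p$ has embedding dimension
$$
(cd+ab)+N^2-cd-(N^2-ab)=2ab.
$$
Thus $R_G$ is a quotient of $W[[x_1,\dots,x_{2ab}]]$. As $R_G$ is a complete intersection of dimension $ab+1$, the kernel is generated by a regular sequence of length $ab$. Flatness allows us to add $p$ to this sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) The scheme $X_N$ is flat over $\Z$ with smooth generic fibre, so it is reduced. Write the projective module $\cO(G)$ as the image of an idempotent $r\times r$ matrix over $A$. The scheme $Y$ of idempotent $r\times r$ matrices of rank $N$ is smooth and affine over $\Z$. Let $\Spec B_0\to Y$ be the affine morphism classifying commutative and cocommutative Hopf algebra structures on the image of the universal idempotent. Locally on $Y$, it is a product with $X_N$. So $B_0$ is reduced and syntomic over $\Z$, and $G$ is the base change of the universal group along a map $B_0\to A$. For $B$ we take a polynomial ring over $B_0$ which surjects onto $A$.

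(2) A subgroup of order $p^n$ lies in $H[p^n]$. Hence $\Sub_n(H)$ is a closed subscheme of a Grassmannian over the universal deformation ring $W[[t_1,\dots,t_{cd}]]$. Its closed points lie over the closed point of that ring, and their residue fields $k'$ are finite over $k$. Let such a point correspond to $G\subset H_{k'}$. Its completed local ring is the ring $R_\phi$, formed over $W(k')$, for $\phi:H_{k'}\to H_{k'}/G$. The result follows from Theorem \ref{isogeny}, since flatness and the complete intersection property descend from the completion and pass to localizations.
\end{proof}

\begin{remark}
The stack $\cM_N$ need not be normal, and its special fibres need not be reduced. Let $\phi$ be multiplication by $p$ on $\mu_{p^\infty}\times\mathbb{Q}_p/\Z_p$. In Serre--Tate coordinates $q,q'$ on the source and target, $\phi$ lifts exactly when $q^p=q'^{\,p}$. So $R_\phi=W[[t,u]]/((1+u)^p-1)$, and Corollary \ref{comparison} transfers this singularity to $\cM_{p^2}$. Commutativity cannot be dropped from Theorem \ref{A}. As observed in \cite{OM}, there are non-commutative group schemes of order $p^2$ in characteristic $p$, and they cannot lift to characteristic zero.
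\end{remark}

\begin{remark}
Madapusi and Mondal \cite{MM} construct an equivalence from a category of $F$-gauges to finite flat $p$-groups over any $p$-adic base, compatible with base change. They describe its inverse explicitly over quasisyntomic bases. The $p$-adic completion of $B_0$ is quasisyntomic. So over any affine $p$-adic base, the $F$-gauge of a finite flat group is a pull-back of one given by that description.
\end{remark}

\section{Explicit lifts}

We now prove Theorem \ref{C}. Let $\fS=W[[x_1,\dots,x_r]]$, and extend $\sigma$ by $\sigma(x_i)=x_i^p$. Let $\xi\in\fS$ have constant term $p$, so that $R=\fS/\xi$ is a regular local ring with residue field $k$. Consider triples $(\fM,F,V)$, where $\fM$ is a finitely generated $\fS$-module and
$$
F:\fM^\sigma\to\fM,\qquad V:\fM\to\fM^\sigma
$$
are linear maps with $FV=\xi$ and $VF=\xi$. Such a triple is a \emph{Breuil window} if $\fM$ is free. It is a \emph{Breuil module} if $\fM$ is killed by a power of $p$ and has projective dimension at most one. The dual of a window is $(\fM^*,V^*,F^*)$.

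\begin{theorem}[Lau, {\cite[\S6]{La}}]\label{Lau}
For every prime $p$, Breuil windows are equivalent to $p$-divisible groups over $R$, compatibly with duality. Breuil modules are equivalent to finite flat groups of $p$-power order over $R$. Setting all $x_i$ equal to zero corresponds to taking the special fibre. For $r=0$ the equivalences are covariant Dieudonn\'e theory, up to a Frobenius twist.
\end{theorem}

We normalize Dieudonn\'e modules so as to absorb this twist. If $M$ is a Dieudonn\'e module and $\fM=\fS\otimes_WM$, then $\fM^\sigma=\fS\otimes_WM^\sigma$. Lifting $F$ and $V$ is therefore a linear problem. In solving it we may choose decompositions of $M$ and $M^\sigma$ independently.

\begin{proposition}\label{liftgroup}
Every finite flat group over $k$ lifts to a group of the same exponent over $W[[x,y]]/(p-xy)$.
\end{proposition}

\begin{proof}
The part of order prime to $p$ is \'etale and lifts uniquely. Let $M$ be the Dieudonn\'e module of the $p$-part, and put $\fS=W[[x,y]]$ and $\xi=p-xy$. The module $\fM=\fS\otimes_WM$ has the same exponent as $M$, and has projective dimension at most one.

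Decompose the cycle $(M,M^\sigma,F,V)$ into blocks by Lemma \ref{blocks}. On the even blocks, lift $(1,p)$ to $(1,\xi)$ and $(p,1)$ to $(\xi,1)$. On the odd blocks, use
$$
\tilde f=\begin{pmatrix}x&p\\1&y\end{pmatrix},\qquad
\tilde v=\begin{pmatrix}-y&p\\1&-x\end{pmatrix}.
$$
Both products are equal to $\xi$. We obtain a Breuil module which reduces to $M$, and Theorem \ref{Lau} gives the lift.
\end{proof}

For polarizations we need a normal form which takes account of an alternating pairing. The pairing need not be perfect.

\begin{lemma}\label{planes}
Let $\beta$ be a non-degenerate alternating form on a finite-dimensional $W[1/p]$-vector space, and let $L_0\supset L_1\supset pL_0$ be lattices. There are a basis $e_1,\dots,e_{2g}$ of $L_0$ and integers $\epsilon_i\in\{0,1\}$ such that the $p^{\epsilon_i}e_i$ form a basis of $L_1$, and the planes spanned by $e_{2i-1},e_{2i}$ are pairwise orthogonal.
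\end{lemma}

\begin{proof}
Choose a basis with the first property, and set
$$
w\Big(\sum c_ie_i\Big)=\min_i\Big(\ord_p c_i+\frac{1-\epsilon_i}{2}\Big).
$$
Then $L_0=\{w\geq0\}$ and $L_1=\{w\geq1/2\}$. Choose $i,j$ minimizing $\ord_p\beta(e_i,e_j)-w(e_i)-w(e_j)$. Since $\beta$ is alternating, $i\neq j$, and we may take $(i,j)=(1,2)$. For $l\geq3$ replace $e_l$ by
$$
e_l-\frac{\beta(e_l,e_2)}{\beta(e_1,e_2)}\,e_1+\frac{\beta(e_l,e_1)}{\beta(e_1,e_2)}\,e_2.
$$
This vector is orthogonal to $e_1$ and $e_2$. By minimality, both correction terms have $w$-value at least $w(e_l)$. So the change of basis and its inverse preserve $L_0$ and $L_1$. We conclude by induction on $g$.
\end{proof}

\begin{proposition}\label{liftabelian}
Let $Z=(z_{ij})$ be a $2\times2$ matrix of variables. Every polarized abelian variety over $k$ lifts to $R=W[[z_{ij}]]/(p+\det Z)$.
\end{proposition}

\begin{proof}
Put $\fS=W[[z_{ij}]]$ and $\xi=p+\det Z$. Let $M$ be the Dieudonn\'e module of the $p$-divisible group of the abelian variety. The polarization gives an alternating form $\beta$ on $M$, which is non-degenerate after inverting $p$ and satisfies $\beta(F-,F-)=p\beta^\sigma$. Extend $\beta$ linearly to $\fM=\fS\otimes_WM$. We shall lift $F$ and $V$ to maps satisfying
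\begin{equation}\label{similitude}
\tilde F\tilde V=\xi,\qquad\tilde V\tilde F=\xi,\qquad\beta(\tilde F-,\tilde F-)=\xi\beta^\sigma.
\end{equation}

Apply Lemma \ref{planes} to $M\supset F(M^\sigma)\supset pM$. This decomposes both $M$ and $M^\sigma$ into orthogonal planes, with $F=\operatorname{diag}(p^\epsilon,p^{\epsilon'})$ on each. Write $\langle\, ,\rangle$ for the standard alternating form on $W^2$. After rescaling by units, the forms on a corresponding pair of planes are
$$
\beta=p^m\langle\, ,\rangle,\qquad\beta^\sigma=p^{m+\epsilon+\epsilon'-1}\langle\, ,\rangle.
$$
If $\epsilon+\epsilon'=1$, we take $\tilde F=\operatorname{diag}(\xi^\epsilon,\xi^{\epsilon'})$ and $\tilde V=\operatorname{diag}(\xi^{\epsilon'},\xi^\epsilon)$.

Among the other planes, let $r_m$ count those with $F=p$ on which $(\beta,\beta^\sigma)$ has exponents $(m,m+1)$. Let $s_m$ count those with $F=1$ and exponents $(m+1,m)$. The forms $\beta$ and $\beta^\sigma$ have the same elementary divisors. Hence $r_m+s_{m-1}=r_{m-1}+s_m$ for all $m$, and so $r_m=s_m$. We can therefore group these planes in pairs. On each pair, the summands of $M$ and $M^\sigma$ are both identified with $W^2\oplus W^2$, with the form
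$$
p^m\langle\, ,\rangle\oplus p^{m+1}\langle\, ,\rangle,
$$
and $F$ and $V$ are both given by $(u,w)\mapsto(pw,u)$.

Let $\bar Z$ be the adjugate of $Z$, so that $Z\bar Z=\bar ZZ=\det Z$ and $\langle Zu,w\rangle=\langle u,\bar Zw\rangle$. Set
$$
\tilde F=\begin{pmatrix}Z&p\\1&-\bar Z\end{pmatrix},\qquad
\tilde V=\begin{pmatrix}\bar Z&p\\1&-Z\end{pmatrix}.
$$
Both products are $\xi$. Moreover,
$$
\langle Zu+pw,Zu'+pw'\rangle+p\langle u-\bar Zw,u'-\bar Zw'\rangle
=\xi\big(\langle u,u'\rangle+p\langle w,w'\rangle\big),
$$
because the mixed terms cancel. This proves \eqref{similitude}.

Since $\xi$ is not a zero divisor, \eqref{similitude} says that $\beta$ is a morphism from the window $(\fM,\tilde F,\tilde V)$ to its dual. By Theorem \ref{Lau}, the $p$-divisible group lifts to $R$ together with its map to its dual. The Serre--Tate theorem \cite[Ch.~V]{Me} gives a formal abelian scheme $Y$ over $R$, with a homomorphism $\lambda:Y\to Y^\vee$ lifting the polarization. It is symmetric by rigidity. The pull-back of the Poincar\'e bundle along $(1,\lambda)$ is ample on the special fibre. Hence $(Y,\lambda)$ is algebraizable by Grothendieck's existence theorem, and $\lambda$ is a polarization.
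\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
(1) If $p=xy$ with $x,y\in\m$, there is a local $W$-algebra map $W[[x,y]]/(p-xy)\to A$. All finite flat groups then lift, by Proposition \ref{liftgroup}. To lift an isogeny, first lift its kernel. Then apply Proposition \ref{embedding} successively to the surjections $A/\m^{r+1}\to A/\m^r$, and pass to the limit.

Conversely, by \cite{TO} a group of order $p$ over $A$ is given by two elements of $A$ whose product is $p$ times a unit. Its special fibre is $\alpha_p$ exactly when both lie in $\m$. A lift of $\alpha_p$ therefore gives the required factorization.

(2) If $p=x_1y_1+x_2y_2$, specialize $Z$ in Proposition \ref{liftabelian} to
$\left(\begin{smallmatrix}-x_1&x_2\\y_2&y_1\end{smallmatrix}\right)$.
For the converse, there is an abelian surface over $\overline{\F}_p$ with a polarization of degree $p^2$ whose universal deformation ring is $W[[z_{ij}]]/(p+\det Z)$. This is proved in \cite{Yu} for all $p$, including $p=2$. A lift of this polarized surface gives a local map from that ring to $A$, and hence the required expression for $p$.
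\end{proof}

We end with the problem mentioned in the introduction. Let $\cM_{p^n}[p^m]$ be the closed substack of $\cM_{p^n}$ consisting of the groups killed by $p^m$. Proposition \ref{liftgroup} shows that its generic fibre is dense. It could still have embedded components in characteristic $p$, and our methods do not exclude them.

\begin{conjecture}
For all $m$ and $n$, the stack $\cM_{p^n}[p^m]$ is flat over $\Z$.
\end{conjecture}

\end{document}
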